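\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Constant scalar curvature metrics on toric blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth projective toric variety, of any dimension, acquires a K\"ahler metric of constant scalar curvature after finitely many blow-ups along smooth torus invariant centers. This was known for surfaces. The K\"ahler class can be taken rational, with polytope arbitrarily close to any given convex body. We use centers of codimension two and fixed points. The former cannot be avoided: in each dimension $n \geq 3$ we give a toric manifold which never acquires such a metric under blow-ups along invariant centers of codimension at least three.
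\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

This paper concerns the conjecture, recorded in \cite{Tip}, that every compact K\"ahler manifold admits a constant scalar curvature K\"ahler (\emph{cscK}) metric after a finite sequence of blow-ups. We settle the toric form of this problem, in which the manifold is toric and the blow-ups must preserve the torus action. We do not treat manifolds which are not toric.

Let $X$ be a smooth projective toric variety of dimension $n \geq 2$. Our results are the following:
\begin{enumerate}
\item There is a sequence of blow-ups $\pi : X' \to X$ along smooth invariant centers, and an ample $\QQ$-divisor $L'$ on $X'$, such that $c_1(L')$ contains a cscK metric. Given any ample divisor $L$ on $X$, however unstable, one can take $L'$ arbitrarily close to $\pi^*L$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).
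\item For $n \geq 3$ this is false if only fixed points are blown up, and even if all invariant centers of codimension at least three are allowed (Theorem~\ref{thm:codim}).
\end{enumerate}

By the work of Donaldson and of Chen and Cheng, the first statement is a problem about a polytope together with the measure which the lattice induces on its boundary. We need the polytope and its boundary to have the same barycenter, and we need an inequality for convex functions. If we were allowed to rescale the measure on each facet, which amounts to passing to a root stack of $X$, both conditions would be easy to arrange (\S\ref{section:examples}). Our first step is to imitate such a rescaling by ordinary blow-ups. The density of the lattice measure on a facet is inversely proportional to the length of its primitive normal, and an arbitrarily small tilt of the facets changes the ratios of these lengths at will (\S\ref{section:imitation}).

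The imitation is only approximate. This is enough for the inequality, but the barycenters must agree exactly. We achieve this over $\RR$ by Brouwer's theorem. To achieve it over $\QQ$ we construct sets of fixed points whose blow-up acts on the relevant integrals as the removal of a single point mass (\S\ref{section:packets}). The equations then separate into instances of Waring's problem over $\QQ$ (\S\ref{section:rational}).

\subsection*{Previous work}
The closest result is due to Tipler \cite{Tip}, who proved that every toric surface admits a cscK metric after a sequence of blow-ups at fixed points. He constructs a family of cscK toric surfaces and shows that every toric surface can be blown up to one of them. In higher dimension, reaching a prescribed model by smooth blow-ups is a factorization problem. Even making a fan $\Sigma$ centrally symmetric in this way, which would force the barycenters to agree, would prove Oda's strong factorization conjecture for the pair $\Sigma, -\Sigma$. That conjecture has been proved in dimension three \cite{TZ}; we do not use it in any dimension.

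Ruled surfaces admit scalar-flat K\"ahler metrics after blowing up enough points \cite{KLP}, with no claim of equivariance. The theorems of Arezzo, Pacard and Singer \cite{AP, APS} and of Boucksom, Jonsson and Trusiani \cite{BJT} produce cscK or extremal metrics on modifications of a space which is already assumed to carry one or to be stable.

Several of our tools are adapted from elsewhere. Donaldson \cite{Don} used edges with long primitive normals to construct an \emph{unstable} toric surface, and Lemma~\ref{lem:lsc} is a variant of his compactness argument for convex functions. The weights in Example~\ref{example:cone} are the K\"ahler--Einstein labels of Legendre \cite{Leg}, and the inequality there is the one behind the criterion of Zhou and Zhu \cite{ZZ}. Lemma~\ref{lem:DCP} is due to De Concini and Procesi \cite{DCP}. The appendix uses the identities of Hilbert and Hausdorff \cite{Hil, Hau}.

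\subsection*{Conventions and notation}
Varieties are complex. We fix dual lattices $N$ and $M$ of rank $n \geq 2$, and dual Euclidean norms on $N_\RR$ and $M_\RR$. Lebesgue measure on $M_\RR$ is normalized by $M$. A \emph{body} is a compact convex subset of $M_\RR$ with $0$ in its interior. We write $b(K)$ for the barycenter of a body $K$ and $h_K(u) := \max_{x \in K} \langle u,x \rangle$ for its support function. Normal fans are formed from outer normals. A \emph{Delzant polytope} is a full-dimensional polytope whose normal fan is rational and smooth. We call it \emph{rational} if its vertices are rational. Rational Delzant polytopes $P$ with normal fan $\Sigma$ correspond to ample invariant $\QQ$-divisors $\sum_u h_P(u) D_u$ on $X(\Sigma)$, where $u$ runs over the primitive ray generators of $\Sigma$.

\section{Weighted Bodies}

Here we set up stability for convex bodies with a measure on the boundary, and study its behavior under limits.

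\subsection{Stability}
The \emph{cone measure} of a body $K$ is the measure $\nu_K$ on $\partial K$ given by $\nu_K(E) := n \vol \{ tx : x \in E,\ 0 \leq t \leq 1 \}$. It satisfies
\begin{equation} \label{polar}
\int_K f \, dx = \int_0^1 t^{n-1} \int_{\partial K} f(tx) \, d\nu_K(x) \, dt .
\end{equation}

\begin{defn}
A \emph{weighted body} is a pair $(K,\sigma)$, where $K$ is a body and $\sigma$ is a Borel probability measure on $\partial K$ such that $\sigma \geq c \nu_K$ for some $c>0$. Those satisfying this inequality for a given $c$ form a set $\W_c$. The \emph{distance} between two weighted bodies is the Hausdorff distance between the bodies plus the L\'evy--Prokhorov distance between the measures.
\end{defn}

Recall that the L\'evy--Prokhorov distance metrizes weak convergence and is bounded by the total variation distance.

\begin{defn}
A function $f$ on a body $K$ is \emph{normalized} if it is continuous, convex, nonnegative, not identically zero, and $f(0)=0$. For a weighted body $(K,\sigma)$ we set
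\[
\Fut(K,\sigma) := \int x \, d\sigma - b(K), \qquad
\lambda(K,\sigma) := \inf_{f \text{ normalized}} \frac{\vol(K) \int f \, d\sigma}{\int_K f \, dx}.
\]
We call $(K,\sigma)$ \emph{balanced} if $\Fut(K,\sigma)=0$, and \emph{stable} if it is balanced and $\lambda(K,\sigma)>1$.
\end{defn}

A normalized function satisfies $f(tx) \leq t f(x)$ for $0 \leq t \leq 1$. By \eqref{polar}, for $0 \leq \theta < 1$ we therefore have
\begin{equation} \label{shell}
\int_{K \setminus \theta K} f \, dx \ \leq\ \frac{1-\theta^{n+1}}{n+1} \int f \, d\nu_K \ \leq\ (1-\theta) \int f \, d\nu_K .
\end{equation}
In particular $\int f \, d\sigma > 0$ and $\lambda(K,\sigma)>0$.

\subsection{Examples} \label{section:examples}

\begin{example} {\bf (Lattice measure)}
Let $P$ be a body which is a polytope with rational facet normals. Each facet lies in a hyperplane $\langle u,x \rangle = d$ with $u \in N$ primitive and $d>0$. The \emph{lattice measure} $\sigma_P$ is $\nu_P/d$ on this facet. This is Lebesgue measure on the facet, normalized by the lattice $u^\perp \cap M$. Write $\ov\sigma_P$ for the probability measure proportional to $\sigma_P$. Unless another measure is named, we regard $P$ as the weighted body $(P,\ov\sigma_P)$ and write $\Fut(P)$, $\lambda(P)$.
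\end{example}

\begin{example} \label{example:roots} {\bf (Roots)}
Attach a positive integer $m_F$ to each facet $F$ of a Delzant polytope $P$. This describes the toric orbifold obtained by taking an $m_F$-th root of each boundary divisor \cite{LT}. Its boundary measure is $\sigma_P/m_F$ on $F$.
\end{example}

\begin{example} \label{example:cone} {\bf (Cone measure)}
Let $K$ be any body with $b(K)=0$, and let $\sigma := \nu_K/(n \vol K)$. Applying \eqref{polar} to linear functions shows that $(K,\sigma)$ is balanced. The first inequality in \eqref{shell}, with $\theta=0$, gives $\lambda(K,\sigma) \geq (n+1)/n$. Hence $(K,\sigma)$ is stable. When $K$ is a rational Delzant polytope, $\sigma$ is proportional to one of the measures in Example~\ref{example:roots}.
\end{example}

\subsection{Limits}

\begin{lem} \label{lem:lsc}
For each $c>0$, the function $\lambda$ is lower semicontinuous on $\W_c$.
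\end{lem}

\begin{proof}
Let $(K_j,\sigma_j) \to (K,\sigma)$ in $\W_c$, and put $\lambda := \lambda(K,\sigma)$. Let $f_j$ be a normalized function on $K_j$ with $\int f_j \, d\sigma_j = 1$. We must show that $\limsup \int_{K_j} f_j \, dx \leq \vol(K)/\lambda$. Pass to a subsequence along which the upper limit is a limit. By \eqref{shell},
\begin{equation} \label{shellj}
\int_{K_j \setminus \theta K_j} f_j \, dx \leq (1-\theta)/c \qquad (0 \leq \theta<1).
\end{equation}
In particular the integrals of the $f_j$ are bounded. The value of a convex function at the center of a ball is at most its mean over the ball, so the $f_j$ are locally uniformly bounded on the interior of $K$. A further subsequence therefore converges there, locally uniformly, to a convex function $f \geq 0$ with $f(0)=0$.

Fix $0<\theta<1$. Then $f_j(\theta x) \to f(\theta x)$ uniformly on a neighborhood of $K$, so
\[
\int f(\theta x) \, d\sigma = \lim_j \int f_j(\theta x) \, d\sigma_j \leq 1 .
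\]
The function $f(\theta x)$ is either zero or normalized on $K$. Hence
\[
\lim_j \int_{\theta K_j} f_j \, dx = \theta^n \int_K f(\theta x) \, dx \leq \vol(K)/\lambda .
\]
Add \eqref{shellj} and let $\theta \to 1$.
\end{proof}

\begin{lem} \label{lem:facets}
Let $v_{i,j} \to v_i$ in $N_\RR$ as $j \to \infty$, for $i$ in a finite set. Put
\[
P_j := \{ x : \langle v_{i,j},x \rangle \leq 1 \text{ for all } i \}, \qquad
P := \{ x : \langle v_i,x \rangle \leq 1 \text{ for all } i \},
\]
and assume that $P$ is bounded. Then $P_j \to P$. Let $v$ be one of the $v_i$, and let $E_j$ be the union of the faces $P_j \cap \{ \langle v_{i,j},x \rangle = 1 \}$ over all $i$ with $v_i=v$. Then $\nu_{P_j}|E_j$ converges weakly to the restriction of $\nu_P$ to $P \cap \{ \langle v,x \rangle = 1 \}$.
\end{lem}

\begin{proof}
The functions $\gamma_j(x) := \max_i \langle v_{i,j},x \rangle$ converge locally uniformly to $\gamma(x) := \max_i \langle v_i,x \rangle$, which is positive away from $0$. Thus $P_j \to P$. Let $C_j$ be the set of $x \neq 0$ such that $\gamma_j(x) \leq 1$ and the maximum defining $\gamma_j(x)$ is attained at an index $i$ with $v_i=v$. For continuous $\phi$,
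\[
\int_{E_j} \phi \, d\nu_{P_j} = n \int_{C_j} \phi \big( x/\gamma_j(x) \big) \, dx .
\]
Away from finitely many hyperplanes, the indicator function of $C_j$ converges pointwise to that of $\{ \langle v,x \rangle = \gamma(x) \leq 1 \}$. We conclude by dominated convergence.
\end{proof}

\begin{cor} \label{cor:continuity}
Fix a finite set $U \subseteq N$ of primitive vectors. On the set of bodies which are polytopes with all facet normals in $U$, with the Hausdorff metric, the maps $P \mapsto (P,\ov\sigma_P)$ and $\Fut$ are continuous, and $\lambda$ is lower semicontinuous.
\end{cor}

\begin{proof}
For the continuity, apply Lemma~\ref{lem:facets} to the vectors $u/h_P(u)$, $u \in U$, which are distinct. Since $\sigma_P \geq \nu_P / \max_{u \in U} h_P(u)$, the map $P \mapsto (P,\ov\sigma_P)$ locally takes values in a single $\W_c$, so Lemma~\ref{lem:lsc} applies.
\end{proof}

\subsection{Existence of metrics}
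The analytic input is the following theorem of Chen and Cheng \cite{CC}, which builds on \cite{Don, ZZ, His}. See also the exposition in \cite{Apo}.

\begin{thm} \label{thm:CC}
Let $P$ be the polytope of an ample invariant $\QQ$-divisor $L$ on a smooth projective toric variety, with $0$ in its interior. Suppose that the functional
\[
\mathcal{L}_P(f) := \int_{\partial P} f \, d\sigma_P - \frac{\sigma_P(\partial P)}{\vol P} \int_P f \, dx
\]
vanishes on affine functions, and that there is $\delta>0$ with $\mathcal{L}_P(f) \geq \delta \int_{\partial P} f \, d\sigma_P$ for all normalized $f$. Then $c_1(L)$ contains a cscK metric.
\end{thm}

These hypotheses, known as uniform K-stability, hold whenever $P$ is stable in our sense: take $\delta = 1 - 1/\lambda(P)$.

\section{Basic Constructions}

\subsection{Imitating a weight} \label{section:imitation}
We first approximate a stable weighted body by polytopes with their lattice measures. We construct a whole ball of approximations, arranged so that $\Fut$ points outward along the boundary of the ball.

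\begin{lem} \label{lem:primitive}
For each nonzero $w \in N_\RR$ there are primitive vectors $u(R) \in N$ such that $u(R)/R \to w$ as $R \to \infty$.
\end{lem}

\begin{proof}
Choose a basis of $N$ in which $w_1 \neq 0$. By the prime number theorem there are primes $p(R)$ with $p(R)/R \to |w_1|$. Let the first coordinate of $u(R)$ be $\pm p(R)$, with the sign of $w_1$. Let the $i$-th coordinate, for $i \geq 2$, be an integer within $1$ of $Rw_i$ which is not divisible by $p(R)$. As $n \geq 2$, this vector is primitive.
\end{proof}

Let $B \subseteq N_\RR$ be the closed unit ball.

\begin{prop} \label{prop:imitation}
Let $(K,\sigma)$ be a stable weighted body and let $\epsilon>0$. There are a finite set $U \subseteq N$ of primitive vectors and a continuous family of bodies $Q(\xi)$, $\xi \in B$, each a polytope with facet normals in $U$, such that:
\begin{enumerate}
\item \label{im1} $Q(\xi)$, with its lattice measure, is at distance less than $\epsilon$ from $(K,\sigma)$ for all $\xi$;
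\item \label{im2} $\lambda(Q(\xi))>1$ for all $\xi$;
\item \label{im3} $\langle \xi, \Fut(Q(\xi)) \rangle > 0$ whenever $|\xi|=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Say $(K,\sigma) \in \W_c$. By Lemma~\ref{lem:lsc} we can shrink $\epsilon$ so that $\lambda>1$ for every member of $\W_{c/8}$ within $\epsilon$ of $(K,\sigma)$. Fix $0<\delta<\min(1/2,\epsilon/12)$. Put
\[
\ell_\xi(x) := \langle \xi, x-b(K) \rangle, \qquad \kappa := \min_{|\xi|=1} \int |\ell_\xi| \, d\sigma .
\]
We have $\int \ell_\xi \, d\sigma = 0$ because $(K,\sigma)$ is balanced, and $\kappa>0$ because the support of $\sigma$ is all of $\partial K$.

\emph{Step 1: a weighted polytope.}
For each $\rho>0$ there is a polytope $Q$ within $\rho$ of $K$ whose facets $F_i$ all have diameter less than $\rho$. Indeed, $K$ is a limit of strictly convex bodies, and any polytope close enough to a strictly convex body has small facets, since otherwise the boundary of that body would contain a segment.

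Project $\sigma$ radially to $\partial Q$. Assign each point of $\partial Q$ to the first facet containing it, and let $\mu_i$ be the mass assigned to $F_i$. Put
\[
a_i := \mu_i/\nu_Q(F_i), \qquad \mu := \sum_i a_i \, \nu_Q|F_i .
\]
As $\rho \to 0$, the radial function of $Q$ converges uniformly to that of $K$. It follows that $\mu \to \sigma$ weakly, and that $a_i \geq c/2$ for all $i$ once $\rho$ is small. We fix $\rho$ and $Q$ so that this holds, so that $(Q,\mu)$ is within $\epsilon/3$ of $(K,\sigma)$, and so that
\begin{equation} \label{margin}
\int \big( \ell_\xi + \delta |\ell_\xi| \big) \, d\mu - \rho > \frac{\delta\kappa}{2}
\quad \text{and} \quad
\ell_\xi(b(Q)) < \frac{\delta\kappa}{4}
\qquad \text{for all } |\xi|=1 .
\end{equation}

\emph{Step 2: two tilts of each facet.}
Write $F_i = Q \cap \{ \langle v_i,x \rangle = 1 \}$ and choose a point $y_i \in F_i$. By Lemma~\ref{lem:primitive} there are primitive vectors $u_i^+$, $u_i^-$, depending on $R$, such that
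\[
v_i^\pm := (1 \pm \delta) a_i u_i^\pm / R \ \longrightarrow\ v_i \qquad (R \to \infty).
\]
For large $R$ the $u_i^\pm$ are all distinct, as the limits of the $u_i^\pm/R$ are distinct. Choose $\eta = \eta(R)>0$ tending to $0$ so slowly that $|v_i^\pm - v_i| = o(\eta)$ for all $i$. Define $Q_R(\xi)$ by the inequalities
\[
\langle v_i^+,x \rangle \leq 1 - \eta \, \ell_\xi(y_i), \qquad
\langle v_i^-,x \rangle \leq 1 + \eta \, \ell_\xi(y_i) \qquad \text{for all } i .
\]
For large $R$ this is a continuous family of bodies. On the facet of $Q_R(\xi)$ with normal $u_i^\pm$, if there is one, we have
\begin{equation} \label{density}
R \, \sigma_{Q_R(\xi)} = \frac{(1 \pm \delta) a_i}{1 \mp \eta \, \ell_\xi(y_i)} \, \nu_{Q_R(\xi)} .
\end{equation}

\emph{Step 3: the family $Q_R$ works for large $R$.}
Consider any sequences $R_j \to \infty$ and $\xi_j \to \xi$ in $B$, and put $Q_j := Q_{R_j}(\xi_j)$. By compactness of $B$, it is enough to check the three properties for infinitely many of the pairs $(Q_j,\xi_j)$.

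By Lemma~\ref{lem:facets}, $Q_j \to Q$, and the cone measure on the union of the facets with normals $u_i^\pm$ converges to $\nu_Q|F_i$. In view of \eqref{density}, after passing to a subsequence we have
\[
R_j \, \sigma_{Q_j} \longrightarrow g \mu
\]
weakly, for some measurable function $g$ with $1-\delta \leq g \leq 1+\delta$. The probability measure proportional to $g\mu$ is within $4\delta < \epsilon/3$ of $\mu$. This gives \eqref{im1} for large $j$. Since
\[
\frac{1-\delta}{1+\delta} \, a_i > \frac{c}{6},
\]
formula \eqref{density} also shows that $Q_j \in \W_{c/8}$ for large $j$. This gives \eqref{im2}.

For \eqref{im3}, suppose that $|\xi_j|=1$ for all $j$. If $\ell_\xi(y_i)>0$, then for large $j$ every $x \in Q_j$ satisfies
\[
\langle v_i^-,x \rangle = \langle v_i^+,x \rangle + o(\eta) \leq 1 - \eta \, \ell_{\xi_j}(y_i) + o(\eta) < 1 + \eta \, \ell_{\xi_j}(y_i).
\]
So $Q_j$ has no facet with normal $u_i^-$, and $g = 1+\delta$ on $F_i$. In the same way $g=1-\delta$ on $F_i$ if $\ell_\xi(y_i)<0$. Hence $g\ell_\xi = \ell_\xi + \delta|\ell_\xi|$ on each facet where $\ell_\xi$ has no zero. On the remaining facets $|\ell_\xi| \leq \rho$, so that $g\ell_\xi \geq \ell_\xi + \delta|\ell_\xi| - \rho$ there. Now \eqref{margin} gives $\int g \ell_\xi \, d\mu > \delta\kappa/2$. As $\int g \, d\mu < 2$, we obtain
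\[
\lim_j \, \langle \xi_j, \Fut(Q_j) \rangle = \frac{\int g \ell_\xi \, d\mu}{\int g \, d\mu} - \ell_\xi(b(Q)) > 0 . \qedhere
\]
\end{proof}

\subsection{Packets} \label{section:packets}
Let $p$ be a vertex of a Delzant polytope $P$, with primitive edge vectors $e_1,\dots,e_n$. Put $w(p) := e_1 + \dots + e_n$. If $t>0$ is less than the lattice length of each edge at $p$, we can \emph{truncate $p$ by $t$}, that is, remove the set
\[
\{ p + x_1e_1 + \dots + x_ne_n : x_i \geq 0,\ x_1 + \dots + x_n < t \}.
\]
The result is a Delzant polytope for the blow-up of the corresponding fixed point.

\begin{defn}
A \emph{packet} of $P$ is a set of $4(n-1)$ vertices $p$ such that $\sum_p w(p)=0$. Its \emph{center} is the mean of these vertices. A \emph{stock of size $m$} is a collection of $m$ disjoint packets with the same center.
\end{defn}

For $r>0$ put
\[
\Phi_r(P) := r \int_{\partial P} (x,1) \, d\sigma_P - \int_P (x,1) \, dx \ \in\ M_\RR \oplus \RR .
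\]
Thus $P$ is balanced if and only if $\Phi_r(P)=0$ for some $r>0$.

\begin{lem} \label{lem:pointmass}
Truncating all vertices of a packet with center $z$ by the same $t$, less than half the lattice length of every edge of $P$, subtracts $g_r(t)\,(z,1)$ from $\Phi_r(P)$, where
\[
g_r(t) := 4(n-1) \left( r(n-1) \frac{t^{n-1}}{(n-1)!} - \frac{t^n}{n!} \right).
\]
\end{lem}

\begin{proof}
Consider one vertex $p$, and put $w=w(p)$. The simplex removed has volume $t^n/n!$ and barycenter $p + tw/(n+1)$. The boundary loses $n$ simplices with barycenters $p + t(w-e_i)/n$ and gains one with barycenter $p+tw/n$. Each of these has lattice measure $t^{n-1}/(n-1)!$. So $\int_{\partial P}(x,1) \, d\sigma_P$ decreases by
\[
\frac{t^{n-1}}{(n-1)!} \Big( (n-1)p + \frac{n-2}{n} \, tw ,\ n-1 \Big).
\]
When we sum over the packet, the terms involving $w$ cancel.
\end{proof}

\begin{lem} \label{lem:stocks}
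Let $A$ be a Delzant polytope and $m \geq 1$. By successive truncations of vertices one can obtain a Delzant polytope $A'$ which has, for each vertex $a$ of $A$, a stock of size $m$ whose vertices all have normal cones contained in the normal cone of $a$.
\end{lem}

\begin{proof}
Truncate each vertex $a$ slightly, and choose an edge $[v,v']$ of the new facet. We build the stock by further small truncations near $v$ and $v'$.

Let $e_1,\dots,e_n$ be the primitive edge vectors at $v$, with $e_1$ pointing to $v'$. Let $x_1,\dots,x_n$ be the corresponding coordinates centered at $v$, and put $y := x_2 + \dots + x_n$ and $J := 2m$. For small $s>0$, truncate the endpoint of our edge $J$ times in succession, by $sJ, s(J-1), \dots, s$. This is possible because the sizes decrease. The $j$-th truncation creates the facet
\[
H_j : \quad x_1 + jy = s \Big( jJ - \binom{j}{2} \Big),
\]
and we let $H_0$ be the facet $x_1=0$. For $0 \leq j < J$, the face $H_j \cap H_{j+1}$ has the $n-1$ vertices
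\[
p_{j,i} = v + s \binom{j+1}{2} e_1 + s(J-j) e_i \qquad (2 \leq i \leq n).
\]
The primitive edge vectors at $p_{j,i}$ are $(j+1)e_1 - e_i$, $-je_1+e_i$, and $e_k-e_i$ for $k \neq 1,i$. With $f := e_2 + \dots + e_n$ we get
\[
\sum_i w(p_{j,i}) = (n-1)e_1, \qquad
\sum_i p_{j,i} = (n-1)v + s(n-1)\binom{j+1}{2} e_1 + s(J-j)f .
\]
Do the same at $v'$, with the same $s$. We obtain vertices $p'_{j,i}$ satisfying these formulas with $v$, $e_1$, $f$ replaced by $v'$, $-e_1$ and some $f'$. Let $S_j$ be the set of all $p_{j,i}$ and $p'_{j,i}$. Then
\[
\sum_{p \in S_j} w(p) = 0, \qquad \sum_{p \in S_j} p = (n-1)(v+v') + s(J-j)(f+f').
\]
The last expression is an affine function of $j$. Hence the sets $S_j \cup S_{J-1-j}$, $0 \leq j < m$, are disjoint packets with a common center.
\end{proof}

\subsection{Rational polarizations} \label{section:rational}
Being balanced is a system of polynomial equations in the support numbers, so a real solution need not in general be a limit of rational ones. Stocks remove this difficulty. Let $m_n$ be the integer provided by Lemma~\ref{lem:waring} for polynomials of degree at most $n$.

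\begin{prop} \label{prop:rational}
Let $P$ be a balanced Delzant polytope with normal fan $\Sigma$. Suppose that $P$ has disjoint stocks of size $m_n$, with centers $z_1,\dots,z_k$, and that $b(P)$ lies in the interior of the convex hull of the $z_a$. Let $\Sigma'$ be the fan obtained by blowing up the fixed points corresponding to all vertices of these stocks. Then $P$ is a Hausdorff limit of balanced rational Delzant polytopes with normal fan $\Sigma'$.
\end{prop}

\begin{proof}
Put $S := \sigma_P(\partial P)$ and $r_0 := \vol(P)/S$. Write $(b(P),1) = \sum_a \beta_a (z_a,1)$ with all $\beta_a>0$. Since $P$ is balanced,
\begin{equation} \label{excess}
\Phi_r(P) = \sum_a (r-r_0) S \beta_a \, (z_a,1).
\end{equation}
Let $\eta>0$ be less than $r_0$ and less than a third of the lattice length of every edge of $P$. For $r \geq r_0$ the polynomial $g_r$ vanishes at $0$ and is strictly increasing on $[0,\eta]$, because $g_r'(t)$ is a positive multiple of $t^{n-2}(r(n-1)^2-t)$. Choose a rational $r>r_0$ so close to $r_0$ that all coefficients in \eqref{excess} lie in the interval $(0,g_r(\eta))$.

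The Delzant polytopes with normal fan $\Sigma$ are parametrized by an open set of support numbers, and each vertex is an integral linear function of these numbers. The condition that the packets in each stock have a common center therefore defines a rational linear subspace. So there are rational Delzant polytopes $P'$ with fan $\Sigma$, arbitrarily close to $P$, in which our stocks are still stocks. Their centers $z'_a$ are rational, and so is $\Phi_r(P')$. The vectors $(z_a,1)$ span $M_\RR \oplus \RR$. Hence, for $P'$ close enough to $P$, we can perturb \eqref{excess} to
\[
\Phi_r(P') = \sum_a y_a \, (z'_a,1), \qquad y_a \in \QQ, \quad 0 < y_a < g_r(\eta).
\]
By Lemma~\ref{lem:waring} we can write $y_a = \sum_{j=1}^{m_n} g_r(t_{a,j})$ with $t_{a,j} \in \QQ \cap (0,\eta)$. Truncate the $j$-th packet of the $a$-th stock of $P'$ by $t_{a,j}$, for all $a$ and $j$. The simplices removed are disjoint. The result is a rational Delzant polytope with normal fan $\Sigma'$, and $\Phi_r$ vanishes on it by Lemma~\ref{lem:pointmass}. It tends to $P$ as $\eta \to 0$ and $P' \to P$.
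\end{proof}

\section{Blow-ups and cscK Metrics}

Recall that blowing up the orbit closure of a cone with primitive generators $u_1,\dots,u_k$ in a smooth fan corresponds to the star subdivision at $u_1 + \dots + u_k$. The center is smooth of codimension $k$.

\subsection{The existence theorem}

\begin{lem}[\cite{DCP}] \label{lem:DCP}
Given a smooth fan and finitely many rational hyperplanes in $N_\RR$, there is a sequence of star subdivisions of two-dimensional cones after which every cone lies on one side of each hyperplane.
\end{lem}

\begin{proof}
The property survives subdivision, so it is enough to treat one hyperplane, say the kernel of $m \in M$. Call a two-dimensional cone with generators $u,u'$ \emph{mixed} if $m(u)>0>m(u')$, and call $m(u)-m(u')$ its weight. Subdivide a mixed cone of maximal weight. A new mixed cone has generators $u+u'$ and some $u''$. If $m(u+u')>0>m(u'')$, then $u,u''$ generated a mixed cone of strictly larger weight before the subdivision. The case of opposite signs is symmetric. So the pair consisting of the maximal weight and the number of cones attaining it decreases lexicographically.
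\end{proof}

\begin{thm} \label{thm:main}
Let $X$ be a smooth projective toric variety of dimension $n \geq 2$, let $(K,\sigma)$ be a stable weighted body, and let $\epsilon>0$. There are a sequence of blow-ups $X' \to X$, first along invariant subvarieties of codimension two and then at fixed points, and an ample invariant $\QQ$-divisor $L'$ on $X'$, such that the polytope of $L'$ is stable and at distance less than $\epsilon$ from $(K,\sigma)$. In particular $c_1(L')$ contains a cscK metric.
\end{thm}

\begin{proof}
Let $U$ and $Q(\xi)$ be as in Proposition~\ref{prop:imitation}. Apply Lemma~\ref{lem:DCP} to the fan of $X$ and all hyperplanes spanned by elements of $U$, and call the result $\Sigma_1$. Every wall of the normal fan of $Q(\xi)$ lies in one of these hyperplanes. So $\Sigma_1$ refines the normal fan of $Q(\xi)$ for every $\xi$.

The variety $X(\Sigma_1)$ is projective, so $\Sigma_1$ is the normal fan of a Delzant polytope $A$. Let $A'$ be given by Lemma~\ref{lem:stocks} with $m=m_n$, and let $\Sigma_2$ be its normal fan. It is obtained from $\Sigma_1$ by blowing up fixed points. For small $t \geq 0$ consider the bodies
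\[
P_t(\xi) := Q(\xi) + tA' .
\]
For $t>0$ this is a Delzant polytope with normal fan $\Sigma_2$. A vertex $a$ of $A$ determines a vertex $q_a(\xi)$ of $Q(\xi)$, whose normal cone contains that of $a$. It depends continuously on $\xi$, and every vertex of $Q(\xi)$ arises in this way. If $p$ is a vertex of $A'$ in the stock attached to $a$, then the corresponding vertex of $P_t(\xi)$ is $q_a(\xi)+tp$, and it has the same primitive edge vectors as $p$. Thus $P_t(\xi)$ has disjoint stocks of size $m_n$ with centers $q_a(\xi) + O(t)$.

By Corollary~\ref{cor:continuity}, $\Fut(P_t(\xi))$ is continuous in $(t,\xi)$, including at $t=0$. So for small $t>0$ we still have $\langle \xi, \Fut(P_t(\xi)) \rangle > 0$ on $\partial B$. By Brouwer's theorem there is $\xi_t \in B$ with $\Fut(P_t(\xi_t))=0$. Choose a sequence $t \to 0$ along which $\xi_t$ converges, say to $\xi_0$. Then $P_t(\xi_t) \to Q(\xi_0)$. By Corollary~\ref{cor:continuity} and Proposition~\ref{prop:imitation}, for $t$ far enough along this sequence the balanced polytope $P := P_t(\xi_t)$ has $\lambda(P)>1$ and is at distance less than $\epsilon$ from $(K,\sigma)$. The convex hull of the centers of its stocks tends to $Q(\xi_0)$, and $b(P)$ tends to $b(Q(\xi_0))$. So we can also assume that $b(P)$ is in the interior of this hull.

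Proposition~\ref{prop:rational} now gives balanced rational Delzant polytopes converging to $P$. They all have the same normal fan $\Sigma'$, obtained from $\Sigma_2$ by blowing up fixed points. By Corollary~\ref{cor:continuity} again, those close enough to $P$ have $\lambda>1$ and are at distance less than $\epsilon$ from $(K,\sigma)$. Let $X' := X(\Sigma')$ and let $L'$ correspond to one of them. The last assertion follows from Theorem~\ref{thm:CC}.
\end{proof}

By Example~\ref{example:cone}, any convex body, translated so that its barycenter is the origin, can serve as $K$. In particular:

\begin{cor} \label{cor:main}
Let $L$ be an ample divisor on a smooth projective toric variety $X$ of dimension $n \geq 2$, and let $\epsilon \in (0,1)$ be rational. There are a sequence of blow-ups $\pi : X' \to X$ along smooth invariant centers and an ample $\QQ$-divisor $L'$ on $X'$ such that $c_1(L')$ contains a cscK metric, and both
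\[
L' - (1-\epsilon)\pi^*L \qquad \text{and} \qquad (1+\epsilon)\pi^*L - L'
\]
are $\QQ$-linearly equivalent to effective $\QQ$-divisors.
\end{cor}

\begin{proof}
Up to $\QQ$-linear equivalence, $L$ is invariant and its polytope $K$ has $b(K)=0$. Apply Theorem~\ref{thm:main} to $K$ with the measure of Example~\ref{example:cone}. We can arrange that the polytope $P'$ of $L'$ satisfies $(1-\epsilon)K \subseteq P' \subseteq (1+\epsilon)K$. The claim follows, since $\pi^*L = \sum_u h_K(u)D_u$ and $L' = \sum_u h_{P'}(u) D_u$, with $u$ running over the ray generators of the fan of $X'$.
\end{proof}

\subsection{Centers of codimension two are necessary}
For $n=2$ all centers in Theorem~\ref{thm:main} are points, and we recover the existence theorem of \cite{Tip}. In higher dimension points do not suffice.

We use two classical facts. A \emph{root} of a complete fan is an element $m \in M$ which takes the value $-1$ on one primitive ray generator and is nonnegative on all the others. For a smooth complete toric variety $Y$, the group $\Aut^0(Y)$ is reductive if and only if the set of roots is invariant under $m \mapsto -m$ \cite{Dem, Cox}. If $Y$ has a cscK metric, then $\Aut^0(Y)$ is reductive \cite{Mat, Lic}.

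\begin{thm} \label{thm:codim}
Let $n \geq 3$, and let $X$ be the projective bundle $\PP(\OO \oplus \OO(n))$ over $\PP^{n-1}$. If $X' \to X$ is any sequence of blow-ups along orbit closures of codimension at least three, then no K\"ahler class on $X'$ contains a cscK metric.
\end{thm}

\begin{proof}
The ray generators of the fan of $X$ in $N=\ZZ^n$ are
\[
e_1, \ \dots, \ e_{n-1}, \quad -e_1 - \dots - e_{n-1} + ne_n, \quad e_n, \quad -e_n .
\]
Let $m \in M$ be the sum of the coordinates. Then $m(-e_n)=-1$, and $m \geq 1$ on every other ray generator. A blow-up of codimension $k \geq 3$ adds a generator which is the sum of $k$ distinct old ones, and on it $m \geq (k-1)-1 \geq 1$. By induction the same property holds for the fan of $X'$. So $m$ is a root of this fan. On the other hand $-m$ is negative on more than one ray generator, so it is not a root. Hence $\Aut^0(X')$ is not reductive.
\end{proof}

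\section{Technical Appendix}

\subsection{Waring's problem over $\QQ$}
It remains to prove the arithmetic statement used in Proposition~\ref{prop:rational}. It matters there that the number of summands depends only on the degree, since the stocks are built before the polynomial is known.

\begin{lem} \label{lem:waring}
For each $d \geq 1$ there is an integer $m_d$ with the following property. Let $g \in \QQ[t]$ have degree at most $d$, vanish at $0$, and be strictly increasing on $[0,\eta]$, where $\eta>0$. Then every rational $y \in (0,g(\eta))$ is a sum of exactly $m_d$ values of $g$ at rational points of $(0,\eta)$.
\end{lem}

We deduce this from the following statement, which is better suited to induction.

\begin{lem} \label{lem:waring2}
For each $d \geq 1$ there is an integer $k_d$ with the following property. For every nonconstant $g \in \QQ[t]$ of degree at most $d$ and every nonempty open interval $I$, the set of sums $g(t_1) + \dots + g(t_{k_d})$ with $t_j \in I \cap \QQ$ contains all rational points of some nonempty open interval.
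\end{lem}

\begin{proof}
If $g$ is linear then one summand suffices, and hence so does any larger number, by fixing the other summands. We may thus assume that $2 \leq \deg g \leq d$, and argue by induction on $d$.

Let $Z$ be a standard Gaussian random variable. Its moment vector $(\mathbb{E}Z, \dots, \mathbb{E}Z^d)$ is rational. It lies in the interior of the convex hull of the points $(q,q^2,\dots,q^d)$, $q \in \QQ$. Otherwise a separating hyperplane would give a nonzero polynomial which is nonnegative on $\RR$ and has nonpositive Gaussian mean. The moment vector is therefore a convex combination, with rational coefficients, of finitely many such points. Clearing denominators, we find $q_1,\dots,q_l \in \QQ$, depending only on $d$ and possibly with repetitions, whose uniform distribution has the same moments as $Z$ up to order $d$.

Choose $\tau \in I \cap \QQ$ with $g''(\tau) \neq 0$. For $a \in \QQ^4$, a combination $a_1Z_1 + \dots + a_4Z_4$ of independent standard Gaussians has the law of $|a|Z$. Comparing moments gives
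\begin{equation} \label{hilbert}
\sum_{i_1,\dots,i_4=1}^{l} g(\tau + a_1q_{i_1} + \dots + a_4q_{i_4}) = l^4 \, \mathbb{E} \, g(\tau + |a|Z) = G(|a|^2),
\end{equation}
where
\[
G(s) := l^4 \sum_{j \geq 0} \frac{g^{(2j)}(\tau)}{2^j j!} \, s^j \ \in\ \QQ[s].
\]
This polynomial is nonconstant and has degree at most $\lfloor d/2 \rfloor$. Every positive rational $s$ is a sum of four rational squares, so $s=|a|^2$ for some $a \in \QQ^4$. There is $s_0>0$ such that all arguments of $g$ in \eqref{hilbert} lie in $I$ whenever $s<s_0$. So each value of $G$ on $\QQ \cap (0,s_0)$ is a sum of $l^4$ values of $g$ on $I \cap \QQ$. Applying the induction hypothesis to $G$ and $(0,s_0)$, we can take $k_d := l^4 k_{\lfloor d/2 \rfloor}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:waring}]
Put $m_d := k_d+1$. Choose $\eta' \in (0,\eta)$ with $k_d \, g(\eta')<y$. Lemma~\ref{lem:waring2} gives a nonempty open interval $I' \subseteq (0,y)$ each of whose rational points is a sum of $k_d$ values of $g$ on $\QQ \cap (0,\eta')$. Since $g$ is continuous and maps $(0,\eta)$ onto $(0,g(\eta))$, there is a rational $t_0 \in (0,\eta)$ with $y-g(t_0) \in I'$. As $y-g(t_0)$ is rational, it is such a sum.
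\end{proof}

\end{document}
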